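# Quantum cohomology via D-modules: the optimal convergence theorem, with applications to blow-ups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guest reconstructs a quantum product from a D-module by a gauge transformation and a change of variables. We determine the exact growth condition under which this construction converges. We show that the condition holds automatically for formal quantizations defined by convergent operators, without homogeneity or positivity. As an application, convergence of big quantum cohomology is preserved by projective bundles, by blow-downs, and by blow-ups along convergent centres. It is therefore a birational invariant in dimension at most four.

## 1. Introduction

Let $x=(x_1,\dots,x_r)$ and $\theta_i=x_i\,\partial/\partial x_i$. A *connection* is a family of commuting operators
$$\nabla_i=h\theta_i+A^{(i)}(x,h),$$
where the $A^{(i)}$ are square matrices over $\mathbb C[[x,h]]$. A *normal form* is an identity
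$$G^{-1}\nabla_iG=h\theta_i+B^{(i)}(x),\qquad G(0,h)=I,$$
with $B^{(i)}$ independent of $h$. In Guest's notation, $A^{(i)}=h\Omega^h_i$ and $G=L_+^{-1}$.

Let $\mathcal G$ be the ring of *Gevrey series* $\sum a_{d,n}x^dh^n$, defined by the bound
$$|a_{d,n}|\le C^{1+|d|+n}\,n!\quad\text{for some }C.$$
Equivalently, $\sum a_{d,n}x^dh^n/n!$ converges near $0$. Thus $\mathcal G$ is stable under holomorphic changes of $x$, and its elements converge after setting $h=0$.

### 1.1 The best previous results

**Guest** [G, Proposition 3.2 and Theorem 5.3] obtains a normal form by Birkhoff factorization, and from it a mirror transformation and a quantum product. Theorem 5.3 assumes that the uncompleted D-module is free of the expected rank and that its operators are homogeneous with $\deg q_i\ge0$. It also assumes that $A^{(i)}$ is linear in $h$, and imposes a condition on a Gröbner basis.

**Formal theory.** Coates–Givental [CG] and Iritani [I1] removed positivity at the level of formal series, using a mirror map into big quantum cohomology. Hinault–Yu–Zhang–Zhang [HYZZ] treat formal and non-archimedean normal forms. The passage from small to big products is due to Hertling–Manin [HM], Iritani [I1] and Reichelt [Re].

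**Convergence.** The strongest criterion I know at a logarithmic point is Iritani's [I2], extended in [CCIT]. It gives convergence of the normal form when
$$|a_{d,n}|\le C^{1+|d|+n}\,|d|^n. \tag{1}$$
Verifying (1) from hypergeometric solutions gave convergence for toric varieties and stacks and for quantum Lefschetz twists [I2, CCIT]. Koto [Ko] treated split toric bundles over a convergent base. Without logarithmic poles, Gevrey series occur in Malgrange's microdifferential Birkhoff problem [M]. Cotti [Co] proved convergence of formal Frobenius manifolds centred at a semisimple point.

**Blow-ups and general projective bundles.** Iritani [I3] and Iritani–Koto [IK] proved formal decomposition theorems, which [KKPY] uses over non-archimedean fields. I know of no general complex convergence theorem in these cases.

I worked without access to the literature. Citations are from memory, and novelty is claimed to the best of my knowledge.

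### 1.2 New results

**Theorem 1.** *Let $\nabla$ be a connection whose residues $N_i=A^{(i)}(0,h)$ are nilpotent and independent of $h$. It has a unique formal normal form, and the following hold.*

*(a) If the $A^{(i)}$ have entries in $\mathcal G$, then so do $G^{\pm1}$, and the $B^{(i)}$ converge. If the $A^{(i)}$ converge, so does $G$.*

*(b) No weaker coefficient bound suffices. Let $r=1$, and let $\varphi(x,h)\notin\mathcal G$ be any series with nonnegative coefficients. Then the matrix $B$ in the normal form of*
$$h\theta_1+x\begin{pmatrix}-1&\varphi\\0&0\end{pmatrix}$$
*diverges.*

The formal statement and the case of convergent $A^{(i)}$ are known. The Gevrey statement and its optimality are new.

Since $|d|^n\le e^{|d|}n!$, the class (1) is contained in $\mathcal G$. The two classes essentially agree for homogeneous series. In general, however, (1) forces the coefficient of each $x^d$ to converge in $h$, and $\mathcal G$ does not. Our proof of Theorem 3 needs this extra generality.

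Next we improve Guest's Theorem 5.3. Let
$$\mathcal A_0=\mathbb C[b_1,\dots,b_r]/(R_1,\dots,R_u)$$
be finite-dimensional, with each $R_j$ a homogeneous polynomial of degree at least two. Choose a monomial basis $P_0,\dots,P_s$ with $P_0=1$ and $P_i=b_i$ for $1\le i\le r$. Put $\Lambda=\{0,r+1,\dots,s\}$.

Write $q$ for $x$, and set $\xi_i=h\theta_i$ and $\mathcal D=\mathbb C[[q,h]]\langle\xi_1,\dots,\xi_r\rangle$. Consider operators of **arbitrary finite order**
$$D_j=\sum_\alpha c_{j\alpha}(q,h)\xi^\alpha,\qquad c_{j\alpha}\in\mathcal G,\qquad \sum_\alpha c_{j\alpha}(0,0)b^\alpha=R_j.$$
Polynomial and convergent coefficients are special cases.

Let $\widehat M$ be the $(q,h)$-adic completion of $M=\mathcal D/\sum_j\mathcal DD_j$. Call $M$ a *formal quantization* if the classes $[P_a(\xi)]$ form a $\mathbb C[[q,h]]$-basis of $\widehat M$. The action of the $\xi_i$ in this basis is then a connection.

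Every quantization in Guest's sense over $\mathbb C[q]$ or $\mathbb C\{q\}$ gives a formal quantization. But the rank of $M$ itself may now exceed $\dim\mathcal A_0$, as happens for non-nef toric manifolds.

**Theorem 2.** *The connection of a formal quantization has a normal form if and only if*

**(C)** *each $D_j|_{q=0}$ maps to zero in $\mathcal A_0[[h]]$ under $\xi\mapsto b$.*

*If (C) holds, the following objects exist.*

1. *A **holomorphic** family $\circ$ of commutative associative products on $\mathcal A_0$ with unit $1$, defined for $(\hat q,\hat t)$ near $0\in\mathbb C^r\times\mathbb C^\Lambda$. It is the original product at $0$, and its Dubrovin connection*
$$d+\frac1h\Big(\sum_i(b_i\circ)\frac{d\hat q_i}{\hat q_i}+\sum_{a\in\Lambda}(P_a\circ)\,d\hat t_a\Big)$$
*is flat.*
2. *A **holomorphic** mirror map $\hat q_i=q_ie^{\gamma_i(q)}$, $\hat t_a=\gamma_a(q)$, with $\gamma(0)=0$.*
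3. *A gauge transformation $G\in GL_{s+1}(\mathcal G)$, with $G|_{q=0}=I$, taking the connection of $\widehat M$ to the pull-back of the Dubrovin connection.*

*These objects are unique, even among formal ones.*

Condition (C) is implicit in Guest's normalization $L_+|_{q=0}=I$. The advance over [I1, I2] is that convergence needs no grading, no explicit solution, and no estimate on the connection matrices.

Finally, let $Y$ be a smooth complex projective variety, with an ample class $\eta$ and a homogeneous basis $\{\phi_a\}$ of $H^*(Y)$. Curve classes are taken modulo torsion. Call $Y$ *convergent* if, for some $C$, its genus-zero Gromov–Witten invariants satisfy
$$|\langle\phi_{a_1},\dots,\phi_{a_n}\rangle_{0,n,d}|\le n!\,C^{\,n+\eta\cdot d}\qquad(n\ge3). \tag{2}$$
This says that the big quantum product converges near the large radius limit.

**Theorem 3.** *Let $X$ be a smooth projective variety.*

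*(a) Let $Z\subset X$ be smooth and connected, of codimension at least two. Then $\mathrm{Bl}_ZX$ is convergent if and only if both $X$ and $Z$ are.*

*(b) For any vector bundle $V$ on $X$ of rank at least two, $\mathbb P(V)$ is convergent if and only if $X$ is.*

**Corollary 4.** *Every smooth projective surface is convergent. Convergence is a birational invariant of smooth projective varieties of dimension at most four. In particular, all smooth projective rational threefolds and fourfolds are convergent. So is $\overline M_{0,n}$ for every $n\ge3$.*

The proofs of Theorems 1 and 2 are self-contained. Theorem 3 also uses a theorem of Ramis and the formal decomposition theorems of [I3, IK], which I know in their arXiv versions. These inputs are stated in §4.

## 2. Proof of Theorem 1

For a polynomial or a matrix of polynomials, let $|\cdot|$ be the sum of the absolute values of all coefficients. This norm is submultiplicative. Write
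$$F=\sum_kF_k=\sum_{k,n}F_{k,n}h^n,$$
with $F_{k,n}$ homogeneous of degree $k$ in $x$.

A matrix $F$ has entries in $\mathcal G$ exactly when
$$[F]_\rho=\sum_{k,n}|F_{k,n}|\,\rho^{k+n}/n!$$
is finite for some $\rho>0$. This norm is also submultiplicative. If $F$ is Gevrey and $F(0,0)=0$, then $[F]_\rho\to0$ as $\rho\to0$. By the Neumann series, a Gevrey matrix with invertible constant term therefore has a Gevrey inverse.

Put $\theta=\sum_i\theta_i$.

**Lemma 5.** *Suppose that $A(0,h)=N$ is constant and nilpotent. There is a unique formal pair $G(x,h)$, $B(x)$ with*
$$h\theta G+AG=GB,\qquad G(0,h)=I.$$
*If $A$ is Gevrey, then $G$ is Gevrey and $B$ converges. If $A$ converges, so does $G$.*

*Proof.* **The recursion.** Let $\nu=\operatorname{ad}N$, and choose $p\ge1$ with $\nu^p=0$. Degree zero gives $B_0=N$. Degree $k\ge1$ gives
$$(kh+\nu)G_k-B_k=F_k,\qquad F_k:=-A_k+\sum_{0<j<k}(G_jB_{k-j}-A_{k-j}G_j). \tag{3}$$
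Let $Sf=(f-f|_{h=0})/h$. Equation (3) is equivalent to its value at $h=0$ together with $(k+\nu S)G_k=SF_k$. Since $\nu$ commutes with $S$, its unique solution is
$$G_k=\sum_{l=1}^{p}(-\nu)^{l-1}k^{-l}S^lF_k,\qquad B_k=(\nu G_k-F_k)|_{h=0}. \tag{4}$$

**A scale of norms.** We use a variant of Nagumo's norms from Cauchy–Kovalevskaya theory. For $f=\sum f_nh^n$, a fixed $\varepsilon>0$ and an integer $m\ge0$, put
$$\|f\|_m=\sum_n|f_n|\,\varepsilon^n\frac{m!}{(m+n)!}.$$
Then
$$
\begin{gathered}
|f_0|\le\|f\|_{m+1}\le\|f\|_m,\\
\|fg\|_m,\ \|gf\|_m\le\|f\|_0\|g\|_m,\\
\|Sf\|_{m+1}\le\frac{m+1}{\varepsilon}\|f\|_m.
\end{gathered}\tag{5}
$$
The first line is immediate. The second follows from $(m+n+n')!\ge n!\,(m+n')!$. The third follows by shifting the summation index.

**The estimate.** Let $A$ be Gevrey. Choose $\varepsilon$ so that $a_k=\|A_k\|_0$ grows at most geometrically. For $k\ge1$ set
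$$u_k=\|G_k\|_{pk}+|B_k|.$$
Only $G_j$ with $j\le k-1$ occur in $F_k$. Hence (5) gives
$$\|F_k\|_{p(k-1)}\le a_k+\sum_{0<j<k}u_j(u_{k-j}+a_{k-j}).$$
For $1\le l\le p$, it also gives
$$\|S^lF_k\|_{pk}\le\|S^lF_k\|_{p(k-1)+l}\le(pk/\varepsilon)^l\,\|F_k\|_{p(k-1)}.$$
The factor $k^l$ cancels the factor $k^{-l}$ in (4). So there is a constant $K$, independent of $k$, such that
$$u_k\le K\Big(a_k+\sum_{0<j<k}u_j(u_{k-j}+a_{k-j})\Big).$$

Let $a(y)=\sum_{k\ge1}a_ky^k$. By the implicit function theorem, the equation $U=K(a+U^2+aU)$ has a holomorphic solution $U=\sum_{k\ge1}U_ky^k$. Induction gives $u_k\le U_k\le C^k$. Thus $B$ converges, and
$$|G_{k,n}|\le C^k\varepsilon^{-n}\frac{(pk+n)!}{(pk)!}\le C^k\varepsilon^{-n}2^{pk+n}\,n!.$$
So $G$ is Gevrey.

If $A$ converges, use the norm $\sum|f_n|\varepsilon^n$ for every $m$. It also satisfies (5), and the same argument shows that $G$ converges. ∎

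Lemma 5 and its proof remain valid if some of the $x_i$ are odd variables. Only the grading and the submultiplicativity of $|\cdot|$ were used.

**Proof of the formal statement and of (a).** The $N_i$ commute by flatness, so $N=\sum N_i$ is nilpotent. Apply Lemma 5 to $A=\sum A^{(i)}$. Any normal form must use the resulting $G$, which proves uniqueness.

Define $B^{(i)}(x,h)$ by $G^{-1}\nabla_iG=h\theta_i+B^{(i)}$. Flatness gives
$$h\theta B^{(i)}-h\theta_iB+[B,B^{(i)}]=0.$$
Apply $S^2$ and put $W=SB^{(i)}$. Since $B$ is independent of $h$,
$$\theta W+[B,SW]=0,\qquad W|_{x=0}=0.$$
A lowest nonzero homogeneous part $W_k$ would satisfy $(k+\nu S)W_k=0$ with $k\ge1$. This operator is invertible, so $W=0$.

Thus $B^{(i)}$ is independent of $h$ and equals $(G^{-1}A^{(i)}G)|_{h=0}$. In the Gevrey case this converges.

**Proof of (b).** Write $\varphi=\sum_n\varphi_n(x)h^n=\sum\varphi_{k,n}x^kh^n$, and try
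$$G=\begin{pmatrix}1&g\\0&1\end{pmatrix},\qquad B=x\begin{pmatrix}-1&\beta(x)\\0&0\end{pmatrix}.$$
The equation becomes $h\,\partial_xg-g+\varphi=\beta$, with $g(0,h)=0$. Writing $J=\int_0^x$, it is solved by
$$g=-\sum_{n\ge0}h^n\sum_{l\ge1}J^l\varphi_{n+l},\qquad 
\beta=\sum_{n\ge0}J^n\varphi_n=\sum_{k,n}\varphi_{k,n}\frac{k!}{(k+n)!}x^{k+n}.$$
By uniqueness, this is the normal form. If $\beta$ converged, nonnegativity of the coefficients would give
$$\varphi_{k,n}\le C^{1+k+n}\frac{(k+n)!}{k!}\le C^{1+k+n}2^{k+n}n!.$$
This contradicts $\varphi\notin\mathcal G$. ∎

## 3. Proof of Theorem 2

### Step 1. The connection matrices are automatically Gevrey

We use a division argument, in the spirit of the division theorems for microdifferential operators.

There are linear maps $\pi:\mathbb C[\xi]\to\operatorname{span}\{P_a(\xi)\}$ and $T_j:\mathbb C[\xi]\to\mathbb C[\xi]$, and a constant $K$, such that
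$$g=\pi g+\sum_j(T_jg)R_j,\qquad \deg T_jg\le\deg g,\qquad |\pi g|,\,|T_jg|\le K|g|. \tag{6}$$
To construct them, choose $\ell$ such that all monomials of degree $\ell$ lie in $(R_1,\dots,R_u)$. Choose homogeneous expressions (6) for the finitely many monomials of degree at most $\ell$. Factor each higher monomial as $\xi^\alpha\xi^\beta$ with $|\beta|=\ell$. On it, let $\pi$ be zero and let $T_j$ take the value $\xi^\alpha T_j\xi^\beta$.

Write elements of $\mathcal D$ as $f=\sum q^dh^nf_{d,n}(\xi)$, with the $\xi_i$ on the right. Products are computed by the rule
$$g(\xi)\,q^d=q^d\,g(\xi+hd).$$
Extend $\pi$ and $T_j$ coefficientwise. The identity in (6) then holds in $\mathcal D$.

Let $\mathfrak m=(q,h)$, put $E_j=D_j-R_j(\xi)\in\mathfrak m\mathcal D$, and define
$$\Phi f=-\sum_j(T_jf)E_j.$$
Then $[f]=[\pi f]+[\Phi f]$ in $M$, and $\Phi^mf\in\mathfrak m^m\mathcal D$. Therefore
$$[f]=\sum_{m\ge0}[\pi\Phi^mf]\quad\text{in }\widehat M. \tag{7}$$
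The columns of $A^{(i)}$ are given by (7) for the monomials $f=\xi_iP_a(\xi)$. In particular, $A^{(i)}(0,0)$ is the matrix $N_i$ of multiplication by $b_i$, which is nilpotent.

To estimate (7), put $\overline f(y,h)=\sum|f_{d,n}|y^{|d|}h^n$, and write $\ll$ for coefficientwise inequality. The series $E=K\sum_j\overline{E_j}$ is Gevrey and has no constant term. Choose $\rho\le1$ with $[E]_\rho\le\frac12$. The coefficient of $y^kh^n$ in $E^m$ is then at most $2^{-m}\rho^{-k-n}n!$.

For a polynomial $g(\xi)$ of degree at most $L$,
$$\overline{g(\xi+hd)}\ll|g|(1+|d|h)^L\ll|g|\,e^{L|d|h}.$$
Consequently, for any operator $g$ of order at most $L$,
$$\overline{\Phi g}\ll\overline g\cdot E(ye^{Lh},h).$$

Let $\kappa$ bound the orders of the $E_j$, and let $f$ be a monomial in $\xi$. The operators $f,\Phi f,\dots,\Phi^mf$ have order at most $L=\deg f+m\kappa$. Hence
$$\overline{\pi\Phi^mf}\ll K\,E(ye^{Lh},h)^m.$$
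The coefficient of $y^kh^n$ on the right is at most
$$K2^{-m}\rho^{-k-n}\sum_{l=0}^n(n-l)!\,\frac{(Lk)^l}{l!}\ \le\ K2^{-m}\rho^{-k-n}e^{L+k}(n+1)\,n!.$$
Here we used $L^l\le l!\,e^L$ and $k^l\le l!\,e^k$.

This coefficient vanishes unless $m\le k+n$, and in that case $L\le\deg f+\kappa(k+n)$. Summing over $m$ gives a bound $C^{1+k+n}n!$. So the $A^{(i)}$ are Gevrey.

### Step 2. Condition (C)

Suppose a normal form exists. Setting $q=0$ shows that $A^{(i)}(0,h)$ is independent of $h$, so it equals $N_i$. Hence $\widehat M/(q)\widehat M=\mathcal A_0[[h]]$, with $\xi_i$ acting as $b_i$. The relations $D_j[1]=0$ now give (C).

Conversely, assume (C). Let $\mathcal D$ act on $\mathcal A_0[[h]]$ by $q\mapsto0$ and $\xi\mapsto b$. By (C) there is a $\mathcal D$-linear map $\widehat M\to\mathcal A_0[[h]]$ sending $[P_a(\xi)]$ to $P_a$. Thus $A^{(i)}(0,h)=N_i$.

Step 1 and Theorem 1 now give a normal form with $G$ Gevrey and $B^{(i)}$ convergent. Separating powers of $h$ in the flatness equation gives
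$$[B^{(i)},B^{(j)}]=0,\qquad\theta_iB^{(j)}=\theta_jB^{(i)}.$$
Therefore $B^{(i)}=N_i+\theta_i\Gamma$, where $\Gamma$ is the convergent series determined by $\theta\Gamma=\sum_i(B^{(i)}-N_i)$ and $\Gamma(0)=0$.

### Step 3. The product and the mirror map

This step follows the method of Hertling–Manin. We extend $\Gamma$ by adding the variables $t_a$, $a\in\Lambda$, one at a time.

Let $\delta_\alpha$ range over the $\theta_i$ and the derivatives in the variables already added. Put $B^{(\alpha)}=N_\alpha+\delta_\alpha\Gamma$, where $N_\alpha=0$ in the added directions. Assume inductively that these matrices commute.

To add $t=t_a$, solve
$$\partial_t\Gamma=P_a(N_1+\theta_1\Gamma,\dots,N_r+\theta_r\Gamma),$$
with the factors in a fixed order and the previous $\Gamma$ as initial value. The Cauchy–Kovalevskaya theorem gives a holomorphic solution. Put $H=\partial_t\Gamma$. Since $\delta_\alpha B^{(\beta)}=\delta_\beta B^{(\alpha)}$,
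$$\partial_t[B^{(\alpha)},B^{(\beta)}]=\delta_\alpha[H,B^{(\beta)}]-\delta_\beta[H,B^{(\alpha)}].$$
Suppose all $[B^{(\alpha)},B^{(\beta)}]$ are $O(t^k)$, as they are for $k=1$. Since $H$ is a monomial in the $B^{(i)}$, the right side is $O(t^k)$. The commutators are therefore $O(t^{k+1})$. So they vanish, and $H$ commutes with every $B^{(\alpha)}$. This completes the induction.

Write $\Gamma(q,t)\,1=\sum_{a=0}^s\gamma_a(q,t)P_a$, and set
$$\hat q_i=q_ie^{\gamma_i},\qquad\hat t_a=\gamma_a\quad(a\in\Lambda).$$
At the origin $(\partial_{t_a}\Gamma)1=P_a$, so the Jacobian is block triangular with identity diagonal blocks. Thus $(\hat q,\hat t)$ are holomorphic coordinates. In them, write
$$\Omega:=\sum_iN_i\frac{dq_i}{q_i}+d\Gamma=\sum_iC_i\frac{d\hat q_i}{\hat q_i}+\sum_{a\in\Lambda}C_a\,d\hat t_a.$$
The matrices $C_0,\dots,C_s$ are holomorphic and commute. Applying $\Omega$ to $1$ shows that $C_a1=P_a$ for all $a$.

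Define $P_a\circ v=C_av$. This product is commutative because $C_aP_b=C_aC_b1=C_bP_a$, and it has unit $1$. It is associative because its multiplication operators commute. At the origin $C_a$ commutes with all $N_i$, so it is ordinary multiplication by $P_a$.

Finally, $d\Omega=\Omega\wedge\Omega=0$, so the Dubrovin connection is flat. Its restriction to $t=0$ is the normal form of Step 2. This proves existence, with $\gamma(q)=\gamma(q,0)$.

### Step 4. Uniqueness

Theorem 1 determines $G$ and $B^{(i)}(q)$. The identity $B^{(i)}1=b_i+\theta_i\sum_a\gamma_aP_a$ then determines the mirror map.

Use the coordinates $(q,v)$ defined by $\hat q_i=q_ie^{\gamma_i(q)}$ and $\hat t_a=\gamma_a(q)+v_a$. Let $\mathbf B=(B^{(i)}(q,v))_i$ be the matrices of the Dubrovin connection in the $q$-directions. The vectors $P_b(\mathbf B)1$ form a basis, and
$$(P_a\circ)\,P_b(\mathbf B)1=P_b(\mathbf B)P_a,\qquad \partial_{v_a}B^{(i)}=\theta_i(P_a\circ).$$
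So $\mathbf B$ modulo $(v)^k$ determines the product modulo $(v)^k$, and hence $\mathbf B$ modulo $(v)^{k+1}$. Induction on $k$ finishes the proof. ∎

**Guest's case.** Suppose the $D_j$ are homogeneous, with $\deg h=\deg b_i=2$. The recursions preserve degrees, so $\gamma_a(q)$ has degree $2-\deg P_a$. If all $\deg q_i\ge0$, then $\gamma_a(q)=0$ for $a>r$. The mirror map is then a change of the variables $q$, together with the scalar term $h^{-1}d\gamma_0$ in the connection.

**Example.** For $r=u=1$ and $R_1=b^{s+1}$, formal freeness is automatic. Take $T_1$ and $\pi$ to be the quotient and remainder on division by $\xi^{s+1}$. Then $gD_1=(1-\Phi)(g\xi^{s+1})$. So $\sum_m\pi\Phi^m$ kills $\mathcal DD_1$ and fixes each $P_a$, which proves that the $[P_a]$ are independent. Theorem 2 therefore applies to every operator $\xi^{s+1}+qD'$, where $D'$ has convergent coefficients and any order.

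## 4. Proof of Theorem 3

Coordinates on odd cohomology are odd variables. A series in such variables converges if the coefficient of each of the finitely many odd monomials converges.

Fix an integral ample class $\omega$ on $X$, and use the same letter for its pull-backs. For a morphism $f:Y\to X$, let $\star$ be the quantum product of $Y$ at $\tau=\sum\tau^a\phi_a$, with the Novikov monomial of $d$ replaced by $y^{\omega\cdot d}$. The quantum connection consists of the operators
$$h\partial_{\tau^a}+\phi_a\star,\qquad hy\partial_y+\omega\star,\qquad h^2\partial_h-\mathcal E\star+h\mu. \tag{8}$$
Here $\mathcal E=c_1(Y)+\sum(1-\frac12\deg\phi_a)\tau^a\phi_a$ and $\mu=\frac12(\deg-\dim Y)$.

### 4.1 One Novikov variable detects convergence

**Lemma 6.** *Assume one of the following:*

*(i) $f$ is a closed embedding, and $\tau_*\in H^{\rm ev}(Y)$ is arbitrary;*

*(ii) $-K_Y$ is $f$-ample, and $\tau_*=0$.*

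*Then $\star$ is defined over $\mathbb C[[y,\tau-\tau_*]]$. It converges near $(0,\tau_*)$ if and only if $Y$ is convergent.*

*Proof.* Choose an integral basis of $H^2(Y)$, and let $w$ denote the exponentials of the corresponding coordinates. Let $t$ denote the coordinates in degrees other than $0$ and $2$. By the unit and divisor axioms, each structure constant has the form
$$\sum_{d,\alpha}c_{d,\alpha}\,y^{\omega\cdot d}w^dt^\alpha,\qquad c_{d,\alpha}=\pm\frac{\langle\phi_a,\phi_b,\phi_c,\phi^{\otimes\alpha}\rangle_{0,|\alpha|+3,d}}{\alpha!}.$$

Fix a norm on $H_2(Y,\mathbb R)$. On effective classes it is comparable to any ample degree. Condition (2) is equivalent to
$$|c_{d,\alpha}|\le C^{1+\|d\|+|\alpha|}. \tag{9}$$
Indeed, $\alpha!$ and $(|\alpha|+3)!$ differ by an exponential factor, and $l$ further divisor insertions contribute at most $C^l\|d\|^l\le C^l\,l!\,e^{\|d\|}$.

Put $k=\omega\cdot d$. Each degree-one class occurs at most once in $\alpha$. So when $c_{d,\alpha}\ne0$, the dimension axiom gives
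$$|\alpha|\le C(1+\|d\|),\qquad |c_1(Y)\cdot d|\le C(1+|\alpha|).$$
In case (i), $\omega$ is ample on $Y$, and we put $m=1+k$. In case (ii), $c_1(Y)+j\omega$ is ample for large $j$, and we put $m=1+k+|\alpha|$. In both cases $m$ is comparable to $1+\|d\|+|\alpha|$ on the nonzero terms.

Consider the coefficient of $y^k$ in case (i), and the coefficient of $y^kt^\alpha$ in case (ii). It is a Laurent polynomial in the remaining variables, with exponents $O(m)$ and with negative exponents only in $w$. This proves that $\star$ is well defined. By Cauchy's inequalities, $\star$ converges exactly when these Laurent polynomials are bounded by $C^m$ on some fixed small polydisc about the base point.

For such Laurent polynomials, the largest coefficient and the supremum on that polydisc differ by a factor of at most $C^m$. One direction is the triangle inequality. For the other, clear denominators, apply Cauchy's inequalities at the centre, and re-expand about $0$ by the binomial theorem. Convergence of $\star$ is therefore equivalent to (9). ∎

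### 4.2 The quoted results

Let $f:Y\to X$ and $Y'$ be as in one of the following cases.

- $Y=\mathrm{Bl}_ZX$, with $Z$ of codimension $c$. Then $Y'$ is the disjoint union of $X$ and $c-1$ copies of $Z$. Let $\lambda$ be minus the class of the exceptional divisor.
- $Y=\mathbb P(V)$, with $V$ of rank $c$, twisted so that $V^\vee$ is globally generated. Then $Y'$ is the disjoint union of $c$ copies of $X$. Let $\lambda=c_1(\mathcal O(1))$.

In both cases $-K_Y$ is $f$-ample, and the natural map $f':Y'\to X$ is a closed embedding on each component. The quantum connection of $Y'$ is the direct sum over its components.

Use the usual grading: $\deg h=2$, $\deg\tau^a=2-\deg\phi_a$, and the Novikov monomial of $d$ has degree $2c_1\cdot d$. Write the Novikov monomials of $Y$ as $Q^{f_*d}\mathfrak q^{\lambda\cdot d}$. Then $\deg\mathfrak q$ is $2(c-1)$ or $2c$ respectively, so it is positive. Identify the Novikov monomial of a class $d$ on $Y'$ with $Q^{f'_*d}$ times the fractional power of $\mathfrak q$ that preserves its degree.

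**Decomposition theorem** (Iritani [I3]; Iritani–Koto [IK]). *For some $e\ge1$, the following exist over the graded completion $\mathbb C[h]((\mathfrak q^{-1/e}))[[Q,\tau]]$:*

- *a map $\tau\mapsto\sigma(\tau)$ from $H^*(Y)$ to $H^*(Y')$, independent of $h$, with invertible Jacobian at $Q=\tau=0$;*
- *an isomorphism $\Psi$ from the quantum D-module of $Y$ to the pull-back by $\sigma$ of that of $Y'$.*

*Both preserve parity and have homogeneous components. The map $\Psi$ intertwines the quantum connections in the $\tau$, Novikov and $h$ directions.*

**Ramis's theorem** [Ra]. *Suppose a linear differential system in $h$, meromorphic at $0$, is formally a direct sum of systems $e^{u/h}\otimes(\text{regular singular})$, with $u\in\mathbb C$. Then every formal power series solution $\sum v_nh^n$ satisfies $|v_n|\le C^{1+n}n!$.*

This is the case of Newton slopes in $\{0,1\}$. The statement for systems follows from the scalar one by the cyclic vector lemma.

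### 4.3 Specialization and the initial value

Substitute $\mathfrak q^{1/e}=1$ and $Q^d=y^{\omega\cdot d}$. In a homogeneous series, each monomial $Q^d\tau^\alpha h^n$ occurs with at most one power of $\mathfrak q$. Also, only finitely many effective classes on $X$ have a given degree. The substitution therefore defines a ring homomorphism to $\mathbb C[[y,\tau,h]]$.

We obtain a point $\sigma_*\in H^{\rm ev}(Y')$ and an invertible formal change of coordinates
$$(y,\tau)\longmapsto(y,\sigma-\sigma_*)$$
fixing the origin. We also obtain an invertible matrix $\Psi(y,\tau,h)$ intertwining the connections (8).

**Lemma 7.** *The matrix $\Psi_0(h)=\Psi(0,0,h)$ and its inverse are Gevrey.*

*Proof.* Compatibility in the $h$ direction gives
$$h^2\partial_h\Psi_0+(-U'+h\mu')\Psi_0-\Psi_0(-U+h\mu)=0. \tag{10}$$
Here the constant matrices $U$ and $U'$ are the Euler multiplications at the two base points.

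At $y=0$ the product of $Y'$ is the cup product. On each component, $U'$ is therefore a scalar $u$ plus cup product with a class $\sum_{j\ge1}n_j$, where $n_j\in H^{2j}$. Conjugation by $h^{\lfloor\deg/2\rfloor}$ turns $h^{-1}n_j\cup$ into $h^{j-1}n_j\cup$. So the $h$-connection of $Y'$ is a direct sum of exponential twists of regular singular systems, as in Ramis's theorem. The same holds for its endomorphism system.

System (10) has polynomial coefficients, and composition with $\Psi_0^{-1}$ identifies it formally with that endomorphism system. Ramis's theorem shows that $\Psi_0$ is Gevrey. Its inverse is Gevrey by §2. ∎

In general $\Psi_0$ diverges. Already for $\mathbb P^1\to\mathrm{pt}$ it consists of the asymptotic series of Bessel functions. This is why we need $\mathcal G$ in place of the class (1).

### 4.4 Transfer of convergence

The argument is symmetric in $Y$ and $Y'$. Suppose that one of them is convergent, meaning for $Y'$ that every component is. Call it side 1, and call the other side 2.

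Let $x=(y,v)$ and $(y,v')$ be the coordinates on the two sides, centred at the base points. Then $v'=v'(x)$ is a formal series. Let $\Theta(x,h)=\Psi^{\pm1}$ be the isomorphism from side 2 to side 1, and put $\Theta_0=\Theta(0,h)$.

Along the radial vector field $\theta$ of the coordinates $x$, the two connections are $h\theta+H$ and $h\theta+B$, where
$$H=(\omega+v)\star_1,\qquad B=(\omega+\theta v')\star_2.$$
Both matrices are independent of $h$, and $H$ converges by Lemma 6. They satisfy
$$h\theta\Theta+H\Theta=\Theta B.$$
At $y=0$ only classes with $\omega\cdot d=0$ contribute. The divisor axiom then gives $B(0)=\omega\,\cup$, which is nilpotent.

Put
$$A=\Theta_0^{-1}H\Theta_0,\qquad G=\Theta_0^{-1}\Theta.$$
Then
$$h\theta G+AG=GB,\qquad G(0,h)=I,\qquad A(0,h)=B(0).$$
By Lemma 7, $A$ is Gevrey. The pair $(G,B)$ is therefore the unique pair of Lemma 5, so $G$ is Gevrey and $B$ converges.

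Since $B\,1=\omega+\theta v'$, the series $v'(x)$ converges. By the inverse function theorem, the coordinate change is biholomorphic near the origin.

The matrix $\Theta|_{h=0}$ also converges. Compatibility in the direction $v^a$, evaluated at $h=0$, gives
$$\Big(\frac{\partial v'}{\partial v^a}\Big)\star_2=(\Theta|_{h=0})^{-1}\,(\phi_a\star_1)\,(\Theta|_{h=0}).$$
The vectors $\partial v'/\partial v^a$ form a holomorphic frame. Hence $\star_2$ converges in the coordinates $x$, and so also in $(y,v')$. By Lemma 6, side 2 is convergent.

Thus $Y$ is convergent if and only if every component of $Y'$ is. This proves Theorem 3. ∎

The proof also shows that, in the convergent case, the specialized decomposition map $\sigma$ is complex analytic and $\Psi$ is Gevrey.

## 5. Proof of Corollary 4

**Dimension at most two.** A point is convergent, so $\mathbb P^n$ is convergent by Theorem 3(b). A curve of positive genus contains no rational curves and is convergent. By Theorem 3(b), all geometrically ruled surfaces are convergent.

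If a surface $S$ has nef canonical class and $d\ne0$ is effective, then $\overline M_{0,0}(S,d)$ has virtual dimension $-1-K_S\cdot d<0$. All genus-zero primary invariants of nonzero degree vanish, so $S$ is convergent.

Every smooth projective surface is obtained by point blow-ups from $\mathbb P^2$, a geometrically ruled surface, or a surface with nef canonical class. Theorem 3(a) now covers all surfaces.

**Dimension at most four.** By weak factorization [AKMW], birational smooth projective varieties are joined by blow-ups and blow-downs with smooth connected centres, through smooth projective varieties. In dimension at most four, the nontrivial centres have dimension at most two and are convergent. By Theorem 3(a), each step preserves convergence in both directions.

**The spaces $\overline M_{0,n}$.** We show by induction on $n$ that $W\times\overline M_{0,n}$ is convergent for every convergent $W$. The case $n=3$ is trivial.

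Keel [Ke] constructs $\overline M_{0,n+1}$ from $\overline M_{0,n}\times\mathbb P^1$ by successive blow-ups along smooth codimension-two centres. Each centre is isomorphic to some $\overline M_{0,a}\times\overline M_{0,b}$ with $a,b<n$. Multiply this construction by $W$. The starting variety is convergent by induction and Theorem 3(b). Each centre is convergent by two applications of the induction hypothesis. Theorem 3(a) completes the induction. ∎
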